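# Laws of the Symmetric Group Have Superlinear Length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the shortest nontrivial word that evaluates to the identity under every substitution from the symmetric group $S_N$. We prove that its length is at least $N^{14/13}/\log^{18}N$ for all large $N$, for any number of variables. Equivalently, every nontrivial element of length $n$ in a free group lies outside some subgroup of index at most $n^{13/14}$ times a power of $\log n$. As far as we know, all earlier bounds for both formulations were linear.

## I. Introduction

A nonempty reduced word $w$ in some generators and their inverses is a *law* of $S_N$ if it becomes the identity whenever permutations from $S_N$ are substituted for the generators. The length of the shortest law measures how well small permutation groups approximate a free group. The question appears in group theory as the growth of the divisibility function [3], [12]. It also appears in automata theory, as the problem of the shortest identical relation of $S_N$ [8], [11].

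The upper bounds have improved considerably. Laws of length $\exp(O(\sqrt N\log N))$ and $\exp(O(\sqrt{N\log N}))$ were given in [11] and [3]. Kozma and Thom [12] then found laws of length $\exp(O(\log^4N\log\log N))$.

Lower bounds have remained close to the trivial one. A word of length $n$ is not a law of $S_{n+1}$, because it can be read along a path. Buskin [6] reduced the number of points to $n/2+2$, so every law has length at least $2N-O(1)$. We know of no earlier bound that exceeds a constant multiple of $N$.

More is known for the related task of separating two words that contain no inverses. Robson [15] separated such words by permutation automata with $O(\sqrt n)$ states, and Xu and Regan [17] give a lower bound in that model. For unrestricted automata, see Robson [14], Chase [7] and Bathie [2]. These upper bounds use the position in the word, modulo a prime, as a clock. A permutation action must undo its step on an inverse letter, so this clock is unavailable for general words.

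We show that the shortest law is superlinear, and by a polynomial factor. For every nonempty reduced word of length $n$, we construct an action on
$$O\big(n^{13/14}\log^{16}n\big)$$
points in which the word moves a point. Hence every law of $S_N$ has length at least $N^{14/13}/\log^{18}N$ for large $N$. We do not determine the true order of growth.

Our construction loosely resembles the two-deletion code of Gabrys and Sala [10], which builds on Brakensiek, Guruswami and Zbarsky [4]. That code cuts a word at marker substrings, hashes the pieces, and uses modular counts of markers to detect what happened to them. We also cut at markers, map the pieces into a small structure, and count markers modulo a small integer. Here the counts serve to keep the ends of each piece apart from all other pieces. We borrow several tools:

- aperiodic markers, whose occurrences are well separated, from [14], [7];
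- folded graphs, from Stallings [16];
- step-by-step exposure of random permutations, from Broder and Shamir [5];
- rounding by discrepancy, from [1], [13].

Section II explains the approach and fixes notation. Section III gives a first construction, which suffices for words with few markers. Section IV handles all words and proves the main theorem, using probability estimates that are established in Section V. Section VI concludes.

## II. Main Ideas and Outline

All graphs have directed edges labelled by generators. We read a generator by crossing an edge forwards, and its inverse by crossing the edge backwards. A graph is *folded* if each letter can be read in at most one way from each vertex.

**Claim 1.** *If $w$ can be read along a path with distinct endpoints in a folded graph with at most $N$ vertices, then $w$ is not a law of $S_N$.*

*Proof.* The edges with a given label form a partial injection, which extends to a permutation of $N$ points. Under these permutations, $w$ sends the first endpoint to the second. ∎

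We must therefore read $w$ in a folded graph with far fewer than $|w|$ vertices. Periodic stretches are easy to compress.

**Example 1.** Let $w=b\,a^{1000}\,b$. Take an $a$-cycle on vertices $0,1,2$. Add a $b$-edge from a new vertex into $0$, and a $b$-edge from $1$ to another new vertex. Since $1000\equiv1\pmod 3$, the word is read between the two new vertices. Five vertices suffice.

The rest of $w$ is cut into *segments*, all of which are read in one small random graph, from independent starting points. They must then be joined in the correct order. A segment can be detached and reconnected if its first and last edges are used by no other segment. However, compression forces a typical edge to be used many times.

We resolve this by passing to a cover with a few sheets. The sheet of a walk is a weighted count of the marked edges that it has crossed. We choose the weights so that each segment starts in a high sheet, descends as it crosses its first markers, stays low, and climbs again as it crosses its last markers. Nearly all traffic then lies in the low sheets, and the end edges are free. About $k$ sheets will accommodate $k^2$ segments per edge, which saves a factor of about $k$.

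We now fix notation. Let $c$ be a new generator and replace $w$ by $cwc^{-1}$. The new word is reduced, and it is a law exactly when the old one is. Let $n$ be its length, assumed sufficiently large. Logarithms are to base 2. Put
$$\lambda=\lceil\log n\rceil,\qquad k=\lceil n^{1/14}\rceil,$$
let $s$ be the power of two in $[k^2\lambda^3,\,2k^2\lambda^3)$, and set
$$r=ks^2,\qquad \ell=kr,\qquad t=100\ell^2,\qquad q=8k\lambda^3. \tag{1}$$
Thus $t=O(k^{12}\lambda^{12})$, $t\le n$ and $k^2t\ge 2n$.

A word has *period* $\pi$ if its letters at distance $\pi$ agree. The theorem of Fine and Wilf [9] states that a word with periods $\pi,\pi'$ and length at least $\pi+\pi'$ has period $\gcd(\pi,\pi')$. A *marker* is a factor of length $2s+1$ that has no period at most $s$.

**Claim 2.** *(a) A word of length greater than $2s$ that contains no marker has a period at most $s$.*

*(b) If $f$ contains a marker, then $f$ and $f^{-1}$ together occur at most $4\ell/s$ times in any word of length at most $\ell$.*

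*Proof.* (a) Two consecutive factors of length $2s+1$ overlap in $2s$ letters. By Fine and Wilf, the greatest common divisor of their least periods is a period of the overlap, and hence of both factors. So all these factors have the same least period, which is a period of the whole word.

(b) Two occurrences of $f$ at distance $d\le s$ would give $f$, and so its marker, the period $d$. The same holds for $f^{-1}$. The total is therefore at most $2(\ell/s+1)\le4\ell/s$. ∎

The first $2s+1$ letters of $w$ form a marker, because $c$ does not recur. Likewise, the last $2s+1$ letters form a marker. Fix a maximal family $\mathcal M$ of disjoint marker occurrences that includes these two. The *gaps* between consecutive members of $\mathcal M$ contain no marker.

Finally, we need the following consequence of Banaszczyk's theorem.

**Lemma 1** ([1]). *There is an absolute constant $C$ such that the following holds. If a real matrix $A$ has $m\ge2$ rows and its columns have Euclidean norm at most $\gamma$, then $\|A\xi\|_\infty\le C\gamma\sqrt{\log m}$ for some vector $\xi$ with entries $\pm1$.*

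## III. Construction – First Attempt

Our first construction extends Example 1. Its cost depends on the number of markers in a word, and not on the length.

**Lemma 2.** *Let $v$ be a factor of $w$ that begins and ends with members of $\mathcal M$ and contains $j$ members. There is a folded graph with $O(js\lambda)$ vertices in which $v$ is read along a path whose endpoints are distinct vertices of degree one.*

The proof wraps each long gap around a short cycle. It is given in the Appendix.

Applied to all of $w$, Lemma 2 gives no saving when markers are dense. We therefore apply it only to the parts where they are sparse.

Cut $w$ into *cells* of $r$ letters, and group the cells into *windows* of $k$ cells. The last cell and the last window may be shorter. A cell is *rich* if at least $s+1$ members of $\mathcal M$ lie entirely inside it. Each window falls under one of three scenarios.

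1. It has no rich cell.
2. It has exactly one rich cell.
3. It has at least two rich cells.

Each window in Scenario 3 produces one *segment*. Let $\mu$ be the first member of $\mathcal M$ in its first rich cell, and let $\mu'$ be the last member in its last rich cell. The segment runs from the last letter of $\mu$ to the first letter of $\mu'$, inclusive.

Mark the first letters of the $s$ members following $\mu$. These marks form the *opening ramp* of the segment. The first letters of the $s$ members preceding $\mu'$ form its *closing ramp*.

Write the segments as $z_1,\dots,z_M$, with lengths $\ell_j\le\ell$. Since $M\le n/\ell+1$,
$$M\ell/t\le k^2. \tag{2}$$
We regard a ramp as a set of positions in its segment. The following properties are immediate.

- The opening ramp of $z_j$ lies in $\{2,\dots,r\}$.
- The closing ramp lies in $\{\ell_j-r+1,\dots,\ell_j-1\}$.
- If $i<i'$ belong to the same ramp, then the factor $z_j[i..i']$ contains a marker.

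The rest of $w$ forms $M+1$ *connectors*. We extend each connector to share one letter with each adjacent segment. Every connector then begins and ends with a member of $\mathcal M$.

**Lemma 3.** *The graphs given by Lemma 2 for the connectors have $O(n\lambda/k)$ vertices in total.*

*Proof.* A member of $\mathcal M$ in a connector is of one of three kinds.

- It lies in a cell that is not rich, or it crosses a cell boundary. There are at most $s+1$ of these per cell.
- It lies in the rich cell of a window in Scenario 2. There are at most $r/s$ of these per window.
- It is the member $\mu$ or $\mu'$ of a segment. There are at most two of these per window.

By (1), the total is $O(ns/r+nr/(\ell s))=O(n/(ks))$. Now apply Lemma 2. ∎

It remains to find room for the segments.

## IV. An Improved Construction

We first define a random graph shared by the segments, and four constraints on it. We then show that segments satisfying the constraints can be joined to the connectors.

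Make the following choices independently and uniformly:

- a permutation of $[t]=\{1,\dots,t\}$ for each generator in $w$, giving a folded graph $H$;
- a starting vertex $\sigma_j\in[t]$ for each segment;
- a sign $\varepsilon_R\in\{\pm1\}$ for each ramp $R$;
- an offset $o_j\in\{1,\dots,q/8\}$ for each segment.

The *trajectory* of $z_j$ is the path that reads it in $H$ from $\sigma_j$. Let $e_j(i)$ be the edge crossed at step $i$. Put $\omega_j(i)=1$ if it is crossed forwards and $\omega_j(i)=-1$ otherwise. Call $z_j$ *simple* if its trajectory repeats no vertex.

Define a real weight $x(e)$ on the edges of $H$ as follows. Start from zero. For each simple segment $z_j$, each of its two ramps $R$, and each $i\in R$, add $\varepsilon_R\,\omega_j(i)/s$ to $x(e_j(i))$.

Let $z_j$ be simple, with opening ramp $R$ and closing ramp $R'$. For $0\le i\le\ell_j$, write
$$-\varepsilon_R+\sum_{i'\le i}\omega_j(i')\,x(e_j(i'))=I_j(i)+E_j(i), \tag{3}$$
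where
$$I_j(i)=-\varepsilon_R+\varepsilon_R\frac{|R\cap[1,i]|}{s}+\varepsilon_{R'}\frac{|R'\cap[1,i]|}{s}.$$
Since $z_j$ is simple, $I_j$ accounts exactly for its own ramps. The error $E_j$ is the contribution of the ramps of other segments. By the positions of the ramps,
$$|I_j(i)|=1\ \text{ for } i\in\{0,1,\ell_j-1,\ell_j\},\qquad I_j(i)=0\ \text{ for } r\le i\le\ell_j-r. \tag{4}$$

**Example 2.** Suppose that $s=4$, $\varepsilon_R=-1$ and $\varepsilon_{R'}=1$. Then $I_j$ starts at $1$ and falls through $\frac34,\frac12,\frac14,0$ at the opening marks. It stays at $0$ until the closing marks, where it returns to $1$ in four steps.

Our first three constraints are the following.

- **(C0)** Every edge of $H$ lies on at most $6k^2$ trajectories.
- **(C1)** The segment $z_j$ is simple.
- **(C2)** $|E_j(i)|\le1/8$ for all $i$.

A cover requires integer weights. The next lemma shows that $qx$ can be rounded without disturbing any trajectory by much. The bit-by-bit procedure is that of [13].

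**Lemma 4.** *If (C0) holds, there are integer weights $y(e)$ such that, for every simple $z_j$ and every $i$,*
$$\Big|\sum_{i'\le i}\omega_j(i')\,(y-qx)(e_j(i'))\Big|\le q/8 .$$

*Proof.* We may assume that some segment is simple. Form a matrix $A$ with one column for each edge. It has one row for each simple $z_j$ and each dyadic interval $J=\{a2^b+1,\dots,(a+1)2^b\}\subseteq[1,\ell_j]$. This row has entry $\omega_j(i)$ in column $e_j(i)$ for $i\in J$, and zeros elsewhere.

There are at most $2M\ell\le4n$ rows. Each position lies in at most $\lambda+1$ dyadic intervals, so (C0) bounds the norm of every column by $k\sqrt{6(\lambda+1)}$. By Lemma 1, every subset of the columns has a signed sum whose entries are at most $\Delta=O(k\lambda)$ in absolute value.

The entries of $qx$ are multiples of $1/s$. For $b=\log s,\dots,1$ in turn, suppose that the current entries are multiples of $2^{-b}$. Add $\pm2^{-b}$ to those that are odd multiples, using the signs just obtained for that subset of columns. The entries become multiples of $2^{-(b-1)}$, and each row sum changes by at most $2^{-b}\Delta$.

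The final vector $y$ is integral and satisfies $\|A(y-qx)\|_\infty\le\Delta$. Every initial interval $[1,i]$ is a disjoint union of at most $\lambda+1$ dyadic intervals. Its error is therefore $O(k\lambda^2)$, which is at most $k\lambda^3=q/8$. ∎

Fix such a $y$ as a function of $H$, the starting vertices and the signs. In particular, $y$ does not depend on the offsets. If (C0) fails, put $y=0$.

The shared graph $G$ has vertex set $[t]\times\mathbb Z_{2q}$. Each edge $e$ from $u$ to $v$ in $H$ gives edges with the same label
$$(u,h)\longrightarrow(v,\,h+y(e)),\qquad h\in\mathbb Z_{2q}.$$
This graph is folded. The *lift* of $z_j$ is the path reading it in $G$ from $(\sigma_j,\,o_j-q\varepsilon_R)$, where $R$ is its opening ramp. After $i$ steps, its second coordinate is the residue of the integer
$$h_j(i)=o_j-q\varepsilon_R+\sum_{i'\le i}\omega_j(i')\,y(e_j(i')).$$
The first and last edges of the lift are its *end edges*. Our last constraint is the following.

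- **(C3)** No lift of another segment crosses an end edge of $z_j$ during its own first $r$ or last $r$ steps.

Call $z_j$ *good* if (C0) holds and $z_j$ satisfies (C1)–(C3).

**Lemma 5.** *An end edge of a good segment is crossed exactly once by the lifts of all the good segments together.*

*Proof.* For every good $z_j$, equation (3), constraint (C2), Lemma 4 and the bound $o_j\le q/8$ give
$$|h_j(i)-qI_j(i)|\le 3q/8. \tag{5}$$

By (C1), the lift of $z_j$ crosses each of its own end edges once. Suppose that another good segment $z_{j'}$ crosses one of them at step $i'$. By (C3), we have $r<i'\le\ell_{j'}-r$, so $I_{j'}(i')=0$ by (4).

The vertex reached at that step is also visited by $z_j$ at some time $i\in\{0,1,\ell_j-1,\ell_j\}$, and $|I_j(i)|=1$. Hence (5) gives
$$q/4\le|h_j(i)-h_{j'}(i')|\le7q/4 .$$
This is impossible, because the two integers must be congruent modulo $2q$. ∎

In Section V we prove the following estimate.

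**Lemma 6.** *Each segment is good with probability at least $1/2$.*

Together, these lemmas give our main result.

**Theorem 7.** *There is an absolute constant $C$ such that every reduced word of length $n\ge2$, in any number of generators, moves a point in some action on at most $Cn^{13/14}\log^{16}n$ points. Consequently, for all large $N$, every law of $S_N$ has length at least*
$$\frac{N^{14/13}}{\log^{18}N}.$$

*Proof.* Short words are covered by the constant. For long words, use the notation above.

Take $\lambda+1$ independent copies of the random construction. By Lemma 6, the probability that some segment is good in none of them is at most $M2^{-\lambda-1}<1$. Fix copies for which this does not happen, and assign each segment to a copy in which it is good.

Form the disjoint union of these copies of $G$ and the connector graphs from Lemma 3. Delete the two end edges of each segment from its assigned copy. By Lemma 5, the deleted edges are distinct, and every segment can still be read from its second letter to its penultimate letter.

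Now consider a segment $z_j$. The preceding connector ends with the first letter of $z_j$, at a vertex of degree one. Identify that vertex with the vertex reached by the lift of $z_j$ after one step. Similarly, identify the initial vertex of the following connector with the vertex reached after $\ell_j-1$ steps.

Each identification attaches one edge to a vertex of a shared graph. It has the same label and direction there as the corresponding deleted edge. Distinct identifications replace distinct deleted edges, so the resulting graph is folded.

The whole word $w$ is now read from the initial vertex of the first connector to the final vertex of the last connector. These two vertices are distinct, and neither took part in an identification. The number of vertices is at most
$$(\lambda+1)\cdot2qt+O(n\lambda/k)=O(k^{13}\lambda^{16})=O(n^{13/14}\log^{16}n).$$
Claim 1 proves the first statement.

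If a law of $S_N$ has length $n\le N^2$, the first statement forces $N<Cn^{13/14}(2\log N)^{16}$. Since $16\cdot14/13<18$, the second statement follows. It is immediate when $n>N^2$. ∎

The stabilizer of the moved point is a subgroup that omits the word. Thus every nontrivial element of length $n\ge 2$ in a free group lies outside a subgroup of index $O(n^{13/14}\log^{16}n)$.

## V. Probability of the Constraints

This section proves Lemma 6. We state three estimates, combine them, and then prove them.

**Lemma 8.** *Constraint (C0) fails with probability $o(1)$. For each $j$, constraint (C1) fails with probability at most $1/50$, and (C3) fails with probability $o(1)$.*

**Lemma 9.** *With probability $1-o(1)$, the intersection of any two simple trajectories has at most $3\lambda$ connected components.*

**Lemma 10.** *For each $j$, the probability that (C1) holds and (C2) fails is at most $1/50+o(1)$.*

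By Lemmas 8 and 10, a given segment is good with probability at least $1-2/50-o(1)$. This proves Lemma 6.

The proofs use one observation repeatedly. Once $H$ is fixed, each prefix of $z_j$ acts as a permutation of $[t]$. The vertex reached after that prefix is therefore uniform, and vertices belonging to different segments are independent. In particular, $e_j(i)$ equals a prescribed edge with probability at most $1/t$.

*Proof of Lemma 8.* Fix $H$ and an edge. The trajectories contain this edge independently, each with probability at most $\ell/t$. By (2), the expected number containing it is at most $k^2$. The Chernoff bound gives probability at most $2^{-6k^2}$ that the number exceeds $6k^2$. There are at most $nt\le n^2$ edges, which proves the assertion for (C0).

For (C1), expose the permutations only as the trajectory needs them. While no vertex has been repeated, the next step is unexposed, because $z_j$ is reduced. Its destination is uniform among at least $t-\ell$ vertices, of which at most $\ell$ have been visited. The failure probability is at most $\ell^2/(t-\ell)\le1/50$.

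For (C3), fix an end edge of $z_j$, another segment $z_{j'}$, and one of its first $r$ or last $r$ steps. The two underlying edges in $H$ coincide with probability at most $1/t$. If they do, the two lifted edges coincide for at most one of the $q/8$ values of $o_{j'}$, since $y$ does not depend on the offsets. By (1) and (2), the total failure probability is at most
$$2\cdot M\cdot2r\cdot\frac1t\cdot\frac8q\le\frac{32k^2r}{\ell q}=\frac{32k}{q}=o(1).\qquad∎$$

*Proof of Lemma 9.* Fix $j\ne j'$. Expose the trajectory of $z_{j'}$, and then expose that of $z_j$ step by step. Call a step of $z_j$ a *hit* if it was previously unexposed and lands on the trajectory of $z_{j'}$. Given the past, each step is a hit with probability at most $(\ell+1)/(t-2\ell)$. Hence there are at least $3\lambda$ hits with probability at most
$$\left(\frac{\ell(\ell+1)}{t-2\ell}\right)^{3\lambda}\le2^{-3\lambda}\le n^{-3}.$$

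Suppose that both trajectories are simple. Every component of their intersection, except possibly one containing $\sigma_j$, is entered by $z_j$ along an edge outside the other trajectory. By simplicity, $z_j$ has not used that edge before, so this step is a hit. Thus more than $3\lambda$ components require at least $3\lambda$ hits. A union bound over at most $n^2$ pairs completes the proof. ∎

*Proof of Lemma 10.* Let $R$ be a ramp of a segment $z_{j'}$ with $j'\ne j$. Let $Y_R$ be the number of $i\in R$ for which $e_{j'}(i)$ lies on the trajectory of $z_j$.

We bound $Y_R^2$ by counting common subpaths. For each ordered pair $(i,i')\in R^2$, let $f$ be the factor of $z_{j'}$ between these two positions, inclusive. Count the occurrences of $f$ or $f^{-1}$ in $z_j$ that are read along the same path of $H$ as this copy of $f$, traversed in reverse in the case of $f^{-1}$. Let $Z_R$ be the sum of these counts over all ordered pairs.

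Each occurrence is counted with probability at most $1/t$. If $i=i'$, there are at most $\ell$ occurrences. Otherwise $f$ contains a marker, and Claim 2(b) allows at most $4\ell/s$. Therefore
$$\mathbb E Z_R\le\frac{s\ell+s^2\cdot4\ell/s}{t}=\frac{5s\ell}{t}.$$
There are at most $2M$ ramps. By (2) and Markov's inequality, with probability at least $49/50$,
$$\sum_R Z_R\le500\,sk^2. \tag{6}$$

Fix $H$ and the starting vertices so that $z_j$ is simple, (6) holds, and the conclusion of Lemma 9 holds. Consider a ramp $R$ of another simple segment. Each component of the intersection of the two trajectories is a subpath of both. So every ordered pair of marked edges of $R$ in the same component contributes to $Z_R$. The Cauchy–Schwarz inequality over the components gives $Y_R^2\le3\lambda Z_R$.

Summing over the ramps of the other simple segments, we obtain
$$\sum_R\Big(\frac{Y_R}{s}\Big)^2\le\frac{1500\,\lambda k^2}{s}\le\frac{1500}{\lambda^2}.$$
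For each $i$, the error has the form $E_j(i)=\sum_R\varepsilon_R\,a_R$ over these ramps. The coefficients are now fixed and satisfy $|a_R|\le Y_R/s$, while the signs are still independent and uniform. Hoeffding's inequality gives
$$\Pr\big[\,|E_j(i)|>1/8\,\big]\le2\exp(-\lambda^2/192000).$$
The sum of these probabilities over the at most $\ell+1$ values of $i$ is $o(1)$. ∎

## VI. Conclusion

We have shown that laws of $S_N$ have length at least $N^{14/13-o(1)}$, and that the divisibility function of a free group is at most $n^{13/14+o(1)}$. The construction cuts a word at markers and wraps its periodic stretches around short cycles. The remaining segments share a few graphs, in which weighted marker counts keep their end edges free.

The exponent has not been optimized. One loss comes from the condition $t=100\ell^2$, which makes trajectories simple. Another comes from using only one marked letter in each marker. It would be interesting to reach the quadratic bound known for identities between positive words [15]. Whether $S_N$ has laws of polynomial length remains open.

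## Appendix: Proof of Lemma 2

Let $P$ be the path spelling $v$ in the Cayley tree of the free group. By Claim 2(a), each gap of $v$ of length greater than $2s$ has a period $\pi\le s$. The gap is reduced and contains two full periods, so its periodic extension in both directions is reduced. This extension labels a line $A$ in the tree that contains the gap.

There are at most $j$ such lines. Let $T$ be their union with $P$. As a subgraph of the Cayley tree, $T$ is folded.

For each line $A$, the intersection $A\cap P$ is a subpath that contains no marker. It therefore contains neither endpoint of $P$. It is also disjoint from every other gap, because a marker separates any two gaps. Let $\alpha_A$ and $\beta_A$ be its endpoints. Call a vertex of $A$ *special for $A$* if it is within distance $2s$ of $\alpha_A$ or $\beta_A$.

*The rest of $T$ meets $A$ only at special vertices.* An edge of $P$ outside $A$ can touch $A$ only at $\alpha_A$ or $\beta_A$.

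Let $B$ be another line. It contains a vertex of $P$ outside $A$, and the geodesic from that vertex to any vertex of $A$ passes through $\alpha_A$ or $\beta_A$. Hence $A\cap B$, if nonempty, contains one of these two vertices.

Moreover, $A\cap B$ has fewer than $2s$ edges. Otherwise, by Fine and Wilf, both lines would be the same periodic extension of their overlap. So every vertex of $A\cap B$ is special for $A$, and by symmetry also for $B$.

*Choosing the cycle lengths.* For a line $A$ with period $\pi$, take a multiple $D$ of $\pi$ with $8s<D\le9s$. Let $d$ be the distance from $\alpha_A$ to $\beta_A$. The interval $[d-4s,\,d+4s]$ contains at most one multiple of $D$.

If it contains a positive multiple $iD$, let $p$ be the least prime not dividing $i$. Then $p=O(\lambda)$, since $i\le n$. If it contains no positive multiple, put $p=1$. Set $c_A=pD=O(s\lambda)$.

The distance between two distinct special vertices of $A$ is either at most $4s$ or lies in $[d-4s,\,d+4s]$. In neither case is it a multiple of $c_A$.

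*Wrapping the lines.* On each line $A$, identify vertices, and the corresponding edges, under translation by $c_A$. This respects labels, because $\pi$ divides $c_A$.

A nonspecial vertex of $A$ lies on no other line, and its only edges are its two edges along $A$. Each residue class on $A$ contains at most one special vertex. Consequently, each class of identified vertices contains at most one special vertex altogether.

If a class contains a special vertex, every edge at another member of the class is identified with an edge at that vertex. If it contains none, all its members lie on one line and have the same two edges after identification. In both cases, each letter can be read from the class in at most one way. The quotient is therefore folded.

The lines contribute $O(js\lambda)$ vertices to the quotient. Every other vertex lies in a member of $\mathcal M$ or in a gap of length at most $2s$, which contributes $O(js)$ more. The endpoints of $P$ lie on no line, so they remain distinct and have degree one. ∎

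## References

[1] W. Banaszczyk, "Balancing vectors and Gaussian measures of $n$-dimensional convex bodies," *Random Structures & Algorithms*, vol. 12, 1998.

[2] G. Bathie, "Separating words with $O(n^{1/4+o(1)})$ states," arXiv:2612.13417, 2026.

[3] K. Bou-Rabee and D. B. McReynolds, "Asymptotic growth and least common multiples in groups," *Bull. London Math. Soc.*, vol. 43, 2011.

[4] J. Brakensiek, V. Guruswami, and S. Zbarsky, "Efficient low-redundancy codes for correcting multiple deletions," in *Proc. SODA*, 2016.

[5] A. Broder and E. Shamir, "On the second eigenvalue of random regular graphs," in *Proc. FOCS*, 1987.

[6] N. V. Buskin, "Economical separability in free groups," *Siberian Math. J.*, vol. 50, 2009.

[7] Z. Chase, "A new upper bound for separating words," arXiv:2007.12097, 2020.

[8] E. D. Demaine, S. Eisenstat, J. Shallit, and D. A. Wilson, "Remarks on separating words," in *Proc. DCFS*, 2011.

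[9] N. J. Fine and H. S. Wilf, "Uniqueness theorems for periodic functions," *Proc. Amer. Math. Soc.*, vol. 16, 1965.

[10] R. Gabrys and F. Sala, "Codes correcting two deletions," arXiv:1712.07222, 2017.

[11] R. A. Gimadeev and M. N. Vyalyi, "Identical relations in symmetric groups and separating words with reversible automata," in *Proc. CSR*, 2010.

[12] G. Kozma and A. Thom, "Divisibility and laws in finite simple groups," *Math. Ann.*, vol. 364, 2016.

[13] L. Lovász, J. Spencer, and K. Vesztergombi, "Discrepancy of set-systems and matrices," *European J. Combin.*, vol. 7, 1986.

[14] J. M. Robson, "Separating strings with small automata," *Inform. Process. Lett.*, vol. 30, 1989.

[15] J. M. Robson, "Separating words with machines and groups," *RAIRO Inform. Théor. Appl.*, vol. 30, 1996.

[16] J. R. Stallings, "Topology of finite graphs," *Invent. Math.*, vol. 71, 1983.

[17] C. Xu and K. Regan, "An improved lower bound for separating words by permutation automata," arXiv:2610.11098, 2026.
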